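# The Grosse–Wulkenhaar measure: uniqueness in two dimensions and continuum limits of the complex model in four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song, Weber and Wulkenhaar obtained a $\lambda\phi^4$ measure on the Moyal plane as a subsequential limit of time averages of its Langevin dynamics. We show that this measure is unique and is the limit of the cutoff Gibbs measures. The dynamics converges to it exponentially fast in total variation, uniformly in the initial condition. We then treat the critical dimension four for the complex field. For $0<\lambda\le1/\pi$ the renormalized cutoff measures are tight, and every limit point is non-Gaussian. For $\lambda>1/\pi$ the renormalized mass diverges for every choice of bare mass.

## 1. Previous results and new results

The Grosse–Wulkenhaar model is $\lambda\phi^4$ theory on Moyal space with a harmonic potential. It has a real and a complex version. We work at the self-dual point $\Omega=1$, with finite noncommutativity $\theta$ and $\lambda>0$.

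**Dimension two.** Wang [W] proved Borel summability in a cardioid domain of couplings. For every $\lambda\ge0$, Song, Weber and Wulkenhaar [SWW, Theorem 1.4] proved that the time averages of the laws of the stochastic quantization equation have an invariant subsequential limit. They left uniqueness open. Benedetti, Chevyrev and Gurau [BCG, footnote 1] note that the identification with the path integral was also unaddressed.

**Dimension four.** This case is the stated goal of [SWW]. The model is perturbatively renormalizable [GW1]. Its beta function vanishes to all orders [DGMR]; that paper treats the complex field and raises the problem of a nonperturbative construction. The planar sector is solved [GW2, GHW] and has spectral dimension $4-\frac2\pi\arcsin(\pi\lambda)$ for $|\lambda|<1/\pi$. The complex matrix model is solved genus by genus [LSZ, BH]. To my knowledge, no interacting measure without cutoff has been constructed for either version.

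### 1.1 Two dimensions, real field

We use the setting of [SWW]. Put $g=\theta\lambda/4$ and $A_{mn}=m+n+1+\theta M^2/4$ for $m,n\ge0$. The space $H^s$ of Hermitian matrices has norm $\|h\|_s^2=\sum A_{mn}^{2s}|h_{mn}|^2$. Let $z$ be the stationary solution of the linear equation. Let $\phi=z+v$ be the global solution, constructed in [SWW], of
$$\partial_t\phi_{mn}=-A_{mn}\phi_{mn}-g:\!\phi^3\!:_{mn}+\dot B^{(mn)} .$$
On Hermitian matrices with indices $0,\dots,N$, put $c_N=\operatorname{diag}\big(\sum_{k\le N}A_{mk}^{-1}\big)$ and
$$\nu_N(d\phi)\propto\exp\Big(-\tfrac12\|\phi\|_{1/2}^2-\tfrac g4\operatorname{Tr}\phi^4+g\operatorname{Tr}(c_N\phi^2)\Big)d\phi .$$

**Theorem A.** For every $\lambda>0$ and $\varepsilon>0$, the measures $\nu_N$ converge weakly on $H^{-1/2-\varepsilon}$ to a probability measure $\nu$. There are $C,c>0$ such that
$$\|\operatorname{Law}\phi(t)-\nu\|_{TV}\le Ce^{-ct}\qquad(t\ge0)$$
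for every random $v(0)\in H^0$ with $(z(0),v(0))$ independent of the future noise. The constants do not depend on $v(0)$.

Thus [SWW, Theorem 1.4] holds without subsequences or time averages, and its limit is always $\nu$.

### 1.2 Four dimensions, complex field

The action is
$$\frac1{(8\pi)^2}\int_{\mathbb R^4}\Big(Z\,\bar\varphi\,(-\Delta+M^2+4|\Theta^{-1}x|^2)\varphi+\frac{Z^2\lambda}2\,\bar\varphi\star\varphi\star\bar\varphi\star\varphi\Big)dx .$$
Choose units with $\theta=4$, pass to the matrix basis, and put $\Phi=Z^{1/2}\varphi$ and $\mu=M^2\in\mathbb R$. Each index $a=1,2,\dots$ has an energy $E_a$. The energies are listed in increasing order, and the value $n\ge1$ occurs $n$ times.

Keep the $N=\Lambda(\Lambda+1)/2$ indices with $E_a\le\Lambda$, where $\Lambda\ge2$. The cutoff measure is $\mathcal Z^{-1}e^{-S}d\Phi$ on complex $N\times N$ matrices, with
$$S=\sum_{a,b}(E_a+E_b+\mu)|\Phi_{ab}|^2+\frac\lambda2\operatorname{Tr}(\Phi\Phi^*)^2. \tag{1}$$
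This is the model of [DGMR, (II.3)].

Let $u_b$ be column $b$ of $\Phi$, and let $E=\operatorname{diag}(E_a)$. By interlacing, $E+\lambda u_bu_b^*$ has the eigenvalues of $E$, except that one copy of each $n$ moves to $n+\eta^b_n$. Here $0\le\eta_n^b\le1$ for $n<\Lambda$, and $\eta^b_\Lambda\ge0$. Hence
$$R_b(x):=1+\lambda\sum_a\frac{|\Phi_{ab}|^2}{E_a-x}=\prod_{n=1}^\Lambda\Big(1+\frac{\eta_n^b}{n-x}\Big). \tag{2}$$
The residue at $x=1$ gives
$$\lambda|\Phi_{1b}|^2=\eta_1^b\,\Pi_b,\qquad \Pi_b:=\prod_{n=2}^\Lambda\Big(1+\frac{\eta_n^b}{n-1}\Big). \tag{3}$$
Define the field-strength constant and the renormalized mass parameter by
$$Z=\exp\mathbb E\log\Pi_1,\qquad \frac1{m_\Lambda(\mu)}=\mathbb E\frac{|\Phi_{11}|^2}{\Pi_1}=\frac{\mathbb E\eta_1^1}\lambda .$$
For the free field these reduce to $Z=1$ and $m_\Lambda=2+\mu$, the inverse propagator of the lowest mode.

**Theorem B.**

**(a)** If $0<\lambda\le1/\pi$, there is $m_*\in[\lambda,\infty)$ such that, for every $m>m_*$ and every $\Lambda\ge2$, some $\mu_\Lambda$ satisfies $m_\Lambda(\mu_\Lambda)=m$. If $\lambda>1/\pi$, then $\inf_\mu m_\Lambda(\mu)\ge c\Lambda$ for some $c>0$ and all large $\Lambda$.

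Now fix $\lambda\le1/\pi$ and $m>m_*$. Take $\mu=\mu_\Lambda$ and $\varphi=Z_\Lambda^{-1/2}\Phi$.

**(b)** For all $\Lambda$, all $b$ and all integers $p\ge1$,
$$\Big\|\sum_aE_a^{-1}|\varphi_{ab}|^2\Big\|_{L^p}\le2\lambda^{-1}e^{1+pm}.$$
The laws of $\varphi$ are tight in the Hilbert space $\{\sum(E_aE_b)^{-4}|\varphi_{ab}|^2<\infty\}\subset\mathcal S'(\mathbb R^4)$. All moments converge along any weakly convergent subsequence.

**(c)** As $\Lambda\to\infty$, $Z_\Lambda\to\infty$. Every limit law has $\mathbb E|\varphi_{ab}|^2>0$ for all $a,b$. For $c,d\ne1$, its connected four-point function $\Gamma_{cd}=\mathbb E[\varphi_{11}\bar\varphi_{c1}\varphi_{cd}\bar\varphi_{1d}]$ satisfies
$$(E_c-1)(E_d-1)\,\Gamma_{cd}=-\lambda\,\mathbb E\big[|\varphi_{11}\varphi_{cd}|^2-|\varphi_{c1}\varphi_{1d}|^2\big], \tag{4}$$
$$\sum_{c\ne1}\Gamma_{cd}=-\mathbb E|\varphi_{11}\varphi_{1d}|^2<0. \tag{5}$$
In particular every limit law is non-Gaussian. Different pairs $(\lambda,m)$ give different limit laws.

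Identity (4) is an exact counterpart of the planar recursion of [GW2]. The bare coupling appears in it unchanged after the cutoff is removed. The threshold $1/\pi$ is the branch point of the planar solution.

**Scope.** Theorem B does not cover the real field, and I do not prove uniqueness of the four-dimensional limit. For $\lambda>1/\pi$ it excludes the renormalization condition above; it does not classify other scalings.

Sections 2–5 prove Theorem B. The main observation is that (1), although not convex, becomes log-concave and ferromagnetic in interlacing coordinates. Section 6 proves Theorem A independently.

## 2. Interlacing coordinates

A random vector is *associated* if any two square-integrable, coordinatewise increasing functions of it have nonnegative covariance. We write $\preceq$ for stochastic domination and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. We use three classical facts.

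- A density satisfying $f(x\vee y)f(x\wedge y)\ge f(x)f(y)$ is associated. This is the FKG inequality [KR].
- Marginals of log-concave densities are log-concave (Prékopa; see [BL]).
- If $V$ is Haar unitary and $D$ is Hermitian with simple spectrum, the eigenvalues of the leading principal minors of $VDV^*$ are uniform on the interlacing triangles with top row $\operatorname{spec}D$ [Ba].

Association, log-concavity and domination pass to weak limits.

Temporarily replace the row energies in (1) by $x_1<\dots<x_N$. Call the column energies $s_b$; until Section 5 we keep $s=E$. As $x\to E$, the measures converge in total variation and with all moments.

Order the columns arbitrarily as $b_1,\dots,b_N$. Let $\xi^k$ be the increasingly ordered spectrum of
$$X_k=\operatorname{diag}(x)+\lambda\sum_{j\le k}u_{b_j}u_{b_j}^*,$$
and let $\sigma_k=\operatorname{Tr}X_k$. Write $x\prec\xi$ for $x_1\le\xi_1\le x_2\le\dots\le x_N\le\xi_N$.

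For one rank-one step from spectrum $x$ to spectrum $\xi$, the coordinates of $u$ in the eigenbasis satisfy
$$r_i:=\lambda|u_i|^2=\frac{\prod_j(\xi_j-x_i)}{\prod_{j\ne i}(x_j-x_i)} .$$
Since $\partial r_i/\partial\xi_j=r_i/(\xi_j-x_i)$, Cauchy's determinant gives the Jacobian $\Delta(\xi)/\Delta(x)$. These Jacobians telescope. Therefore $(\xi^1,\dots,\xi^N)$ has density
$$\frac{(\pi/\lambda)^{N^2}}{\mathcal Z\,\Delta(x)}\,\mathbf 1_{\{x\prec\xi^1\prec\dots\prec\xi^N\}}\,\Delta(\xi^N)\exp\Big(-\frac{|\xi^N|^2-|x|^2}{2\lambda}-\sum_k\frac{(s_{b_k}+\mu)(\sigma_k-\sigma_{k-1})}\lambda\Big). \tag{6}$$
With $i_n=n(n+1)/2$, we have $\xi^1_{i_n}\to n+\eta_n^{b_1}$ as $x\to E$.

**Lemma 1.** For all $\mu$ and $\Lambda$:

1. The vector $(\eta^b_1,\dots,\eta^b_\Lambda,\operatorname{Tr}\Phi\Phi^*)$ is associated.
2. The law of $\eta^b_1$ is log-concave.
3. If $E_b\le E_d$, then $(\eta^d_n)_n\preceq(\eta^b_n)_n$.

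*Proof.* The support of (6) is convex and closed under $\vee$ and $\wedge$. On it, the log-density is a sum of concave one-variable terms and terms $\log(\xi^N_j-\xi^N_i)$. The latter are concave and supermodular. Taking $b_1=b$ proves 1 and 2.

For 3, compare the orders $(b,d,\dots)$ and $(d,b,\dots)$, which have the same $\xi^2$. Given $\xi^2$, the coordinates of $\xi^1$ are independent and range over the same intervals in both cases. Their densities are proportional to $e^{(E_d-E_b)t/\lambda}$ in the first case and to $e^{-(E_d-E_b)t/\lambda}$ in the second. ∎

The next lemma shows that different columns behave alike at high energy. Put $\delta^b_n=\mathbb E\eta_n^1-\mathbb E\eta_n^b\ge0$.

**Lemma 2.** Uniformly in $\mu$ and $\Lambda$,
$$\delta_n^b\le C_b\,n^{-1/2}\quad(n<\Lambda),\qquad \delta^b_\Lambda\le C_0\Lambda,\quad C_0=2+\sqrt\lambda .$$

*Proof.* Fix $n<\Lambda$. Put $r=\lfloor\sqrt n\rfloor$ and $k=r(r+1)/2\le n$. Place the $k$ columns with $E_b\le r$ first. Consider the triangle
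$$\{\xi^l_i:\ 1\le l\le k,\ i_n-l<i\le i_n\}.$$
Let $\mathcal G$ be the event that its top row lies in the open interval $(x_{i_n},x_{i_n+1})$.

When $x=E$, the eigenvalues $n$ and $n+1$ of $X_k$ almost surely have their minimal multiplicities, $n-k$ and $n+1-k$. Indeed, a larger multiplicity is a polynomial condition on the columns, and it fails for small orthogonal columns in the relevant eigenspace. By interlacing, the top row then lies in $(n,n+1)$. Hence $\mathbb P(\mathcal G)\to1$ as $x\to E$.

Given $\xi^k$, the only constraints linking the triangle to other variables are
$$\xi^{l-1}_{i_n-l+1}\le\xi^l_{i_n-l+1},\qquad \xi^l_{i_n}\le\xi^{l-1}_{i_n+1}.$$
They hold automatically on $\mathcal G$, because $\xi^{l-1}_{i_n-l+1}\le x_{i_n}$ and $\xi^{l-1}_{i_n+1}\ge x_{i_n+1}$.

So on $\mathcal G$, given $\xi^k$, the triangle is distributed as the minor spectra of a $k\times k$ matrix $\Xi$. The spectrum of $\Xi$ is the top row. Its law is the unitarily invariant one weighted by $\exp(-\lambda^{-1}\sum_bE_b\Xi_{bb})$. If column $b$ is placed first, $\xi^1_{i_n}$ has the law of $\Xi_{bb}$, and $\xi^k$ does not depend on this choice.

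Integration by parts along the infinitesimal conjugation $\Xi\mapsto[e_{1b},\Xi]$, applied to the function $\Xi_{1b}$, gives
$$\mathbb E(\Xi_{11}-\Xi_{bb})=\lambda^{-1}(E_b-1)\,\mathbb E|\Xi_{1b}|^2 .$$
The sum $\sum_{b\ne1}|\Xi_{1b}|^2$ is the variance of a spectral measure on an interval of length less than 2, so it is at most 1. Letting $x\to E$ gives
$$\sum_{d:\,2\le E_d\le r}\frac{\delta_n^d}{E_d-1}\le\frac1\lambda .$$
Energy $j$ occurs $j$ times, and $\delta_n^d$ is nondecreasing in $E_d$. Thus $\delta_n^b\le1/(\lambda(r-E_b+1))$ when $r\ge E_b\ge2$. Together with $\delta_n^b\le1$, this proves the first bound.

For the second, put $W_b=\mathbb E|u_b|^2$. Since $\sum_n\eta_n^b=\lambda|u_b|^2$, we have $\delta_\Lambda^b\le\lambda(W_1-W_b)$. Integration by parts in $u_1$ gives
$$N=\mathbb E[u_1^*(E+1+\mu+\lambda\Phi\Phi^*)u_1]\ge\mu W_1+\lambda W_1^2. \tag{7}$$
Hence $\lambda W_1\le\mu_-+\sqrt{\lambda N}$, where $\mu_-=\max(-\mu,0)$.

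Given the other columns, $u_b$ has density proportional to $\exp(-u^*Hu-\frac\lambda2|u|^4)$, where $H=E+E_b+\mu+\lambda\sum_{d\ne b}u_du_d^*$. The last sum has a kernel, so $H$ has an eigenvalue $h\le2\Lambda+\mu$. Integrate the derivative of the density with respect to the squared modulus of the corresponding coordinate. The boundary term at $0$ gives
$$h+\lambda\,\mathbb E\big[|u_b|^2\mid (u_d)_{d\ne b}\big]\ge0.$$
Therefore $\lambda W_b\ge\mu_--2\Lambda$. Since $N\le\Lambda^2$, the second bound follows. ∎

## 3. Exact identities and the moment bound

Put
$$T_b=1+\lambda\sum_{a\ne1}\frac{|\Phi_{ab}|^2}{E_a-1}.$$
The constant term of the Laurent expansion of (2) at $x=1$ gives
$$T_b=\Pi_b\Big(1-\eta_1^b\sum_{n=2}^\Lambda\Big[\frac1{n-1}-\frac1{n-1+\eta_n^b}\Big]\Big).$$
The sum lies in $[0,1]$ by telescoping, so
$$(1-\eta_1^b)\,\Pi_b\le T_b\le\Pi_b. \tag{8}$$

Following [DGMR, GW2], we combine a Ward identity with the Dyson–Schwinger equation. Let $Y=\Phi\Phi^*$, and let $\partial_{ab},\bar\partial_{ab}$ be the derivatives in $\Phi_{ab},\bar\Phi_{ab}$. For $a\ne1$, the vector field
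$$L_a=\sum_d(\Phi_{1d}\partial_{ad}-\bar\Phi_{ad}\bar\partial_{1d})$$
is divergence free and annihilates $\Phi^*\Phi$. Thus $L_aS=(E_a-1)Y_{1a}$. For smooth $F$ with polynomially bounded derivatives, integration by parts gives
$$(E_a-1)\,\mathbb E[Y_{1a}\Phi_{ab}F]=\mathbb E[\Phi_{1b}F+\Phi_{ab}L_aF],$$
$$\mathbb E\,\bar\partial_{1b}F=\mathbb E\Big[F\Big((1+E_b+\mu)\Phi_{1b}+\lambda\sum_aY_{1a}\Phi_{ab}\Big)\Big].$$
With $\mathcal L=1+\mu+\lambda Y_{11}+\lambda\sum_{a\ne1}(E_a-1)^{-1}$, these combine to
$$\mathbb E[(\mathcal L+E_b)\Phi_{1b}F]=\mathbb E\Big[\bar\partial_{1b}F-\lambda\sum_{a\ne1}\frac{\Phi_{ab}L_aF}{E_a-1}\Big]. \tag{9}$$

**Lemma 3.** Identity (4) holds for $\Phi$. Moreover, for $d\ne1$,
$$\mathbb E\big[T_d|\Phi_{11}|^2-T_1|\Phi_{1d}|^2\big]=(E_d-1)\,\mathbb E|\Phi_{11}\Phi_{1d}|^2. \tag{10}$$

*Proof.* For $b\ne d$ and any $c$, take $F=\bar\Phi_{cb}\Phi_{cd}\bar\Phi_{1d}$. Write $M_a=\Phi_{ab}\bar\Phi_{cb}\Phi_{cd}\bar\Phi_{ad}$. Then (9) reads
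$$\mathbb E[(\mathcal L+E_b)M_1]-\lambda\sum_{a\ne1}\frac{\mathbb EM_a}{E_a-1}=\begin{cases}\mathbb E[T_b|\Phi_{1d}|^2],&c=1,\\[2pt] -\dfrac\lambda{E_c-1}\,\mathbb E|\Phi_{cb}\Phi_{1d}|^2,&c\ne1.\end{cases}$$
Exchanging $b$ and $d$ conjugates every $M_a$. Subtract the conjugate of the exchanged identity. Only $(E_b-E_d)\mathbb EM_1$ remains on the left. Now set $b=1$. ∎

**Proof of Theorem B(b).** Write $q=|\Phi_{11}|^2$, $\eta=\eta_1^1$ and $\Pi=\Pi_1$. Thus $\lambda q=\eta\Pi$ and $\mathbb E\eta=\lambda/m$.

In (9), take $b=1$ and $F=h(q)/\Phi_{11}$ with $h(0)=0$. This gives
$$\mathbb E[(\mathcal L+1)h(q)]=\mathbb E[T_1h'(q)].$$
Choosing $h=1-e^{-q/\epsilon}$ and letting $\epsilon\to0$ shows that $\mathbb E(\mathcal L+1)\ge0$. Choosing $h=q^p$ and using (8) then gives
$$\operatorname{Cov}(q^p,\lambda Y_{11})\le p\,\mathbb E[q^{p-1}\Pi].$$
The measure is invariant under transposition. We may therefore replace $\lambda Y_{11}$ by $\lambda|u_1|^2=\sum_n\eta_n^1$.

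The functions $q$, $\Pi$, $\eta$ and $\sum_n\eta_n^1-\log\Pi$ are all increasing in $(\eta_n^1)_n$. Two uses of association give
$$\operatorname{Cov}(q^p,\log\Pi)\le p\,\mathbb E[q^{p-1}\Pi]\le p\,\frac{\mathbb E[q^{p-1}\Pi\eta]}{\mathbb E\eta}=pm\,\mathbb Eq^p .$$
With $P=\Pi/Z$, this says $\mathbb E[\eta^pP^p(\log P-pm)]\le0$.

For $t>0$ we have $t^p\le t^p(\log t-pm)+e^{p(1+pm)}$. Using association once more,
$$\mathbb E\eta^p\;\mathbb EP^p\le\mathbb E[\eta^pP^p]\le e^{p(1+pm)}\,\mathbb E\eta^p .$$
By Lemma 1(3), it follows that
$$\|\Pi_b/Z\|_{L^p}\le e^{1+pm}\quad\text{for every }b. \tag{11}$$
Finally, $\lambda\sum_a|\Phi_{ab}|^2/E_a\le R_b(0)\le2\Pi_b$, which proves the stated bound.

Since $\sum_bE_b^{-3}<\infty$, the sum $\sum(E_aE_b)^{-3}|\varphi_{ab}|^2$ has bounded moments of all orders. Compact embedding gives tightness, and uniform integrability gives convergence of moments. ∎

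## 4. The limit measures: proof of Theorem B(c)

Take a weakly convergent subsequence. By (8) and (11), we can refine it so that all the variables $\varphi_{ab}$, $\eta_1^b$, $\Pi_b/Z$, $T_b/Z$ converge jointly in law and $1/Z$ converges. By Skorokhod's theorem we may assume almost sure convergence. Call the limits $\varphi_{ab},\eta^b,p_b,t_b$.

All joint moments converge. So (4) holds in the limit, and
$$\lambda|\varphi_{1b}|^2=\eta^bp_b,\qquad t_b\ge(1-\eta^b)p_b,$$
$$\mathbb E[t_d|\varphi_{11}|^2]=\mathbb E\big[|\varphi_{1d}|^2\big(t_1+(E_d-1)|\varphi_{11}|^2\big)\big]. \tag{12}$$

**Step 1: no entry vanishes.** A monotone coupling from Lemma 1(3), together with Lemma 2, gives
$$\mathbb E\log(\Pi_b/Z)\ge-\sum_{n\ge2}\frac{\delta_n^b}{n-1}\ge-C_b' .$$
With (11) and Fatou's lemma, this shows that $p_b>0$ almost surely.

Each $\eta^b$ has a log-concave law on $[0,1]$, which is either a point mass or atomless. Since $\mathbb E\eta^1=\lambda/m\in(0,1)$, we have $0<\eta^1<1$ almost surely. By domination, $\eta^b<1$. Hence $\varphi_{11}\ne0$ and $t_b>0$ almost surely.

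By (12), $\varphi_{1d}$ is not identically zero. So $\eta^d$ has no atom at $0$, and $\varphi_{1d}\ne0$ almost surely. By transposition, the same holds for $\varphi_{c1}$. If $\varphi_{cd}$ vanished identically, (4) would give $\mathbb E|\varphi_{c1}\varphi_{1d}|^2=0$, a contradiction.

**Step 2: no part of $T_b/Z$ escapes to infinite energy.** Define
$$\zeta_b=t_b-\lambda\sum_{a\ne1}\frac{|\varphi_{ab}|^2}{E_a-1}.$$
By Fatou's lemma, $\zeta_b\ge\lim1/Z\ge0$. We show that $\zeta_b=0$.

For bounded $x$, the terms with $E_a>J$ contribute $O(T_b/J)$ to $R_b(x)-T_b$. Therefore, locally uniformly off the positive integers,
$$R_b(x)/Z\longrightarrow r_b(x):=\zeta_b+\lambda\sum_a\frac{|\varphi_{ab}|^2}{E_a-x}. \tag{13}$$
Note that $r_b(-\kappa)\downarrow\zeta_b$ as $\kappa\to\infty$.

Divide (12) by $E_d^2$ and sum over $d$. The right side is finite by part (b) and transposition. But $\sum_dE_d^{-2}=\sum_n1/n=\infty$. Hence $\mathbb E[t_d|\varphi_{11}|^2]\to0$ along some sequence of indices $d$. Since $\varphi_{11}\ne0$, it follows that $\zeta_d\to0$ in probability along this sequence.

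At finite cutoff, couple $(\eta_n^d)_n$ below $(\eta_n^1)_n$. For $\kappa\ge1$, the variable $\log(R_1(-\kappa)/R_d(-\kappa))$ is then nonnegative. By Lemma 2 its mean is at most
$$\sum_n\frac{\delta_n^d}{n+\kappa}\le C_0+C_d''\kappa^{-1/2}.$$
Markov's inequality gives, for $\tau,L>0$,
$$\mathbb P\big(R_1(-\kappa)>\tau Z\big)\le\mathbb P\big(R_d(-\kappa)\ge\tau e^{-L}Z\big)+\frac{C_0+C_d''\kappa^{-1/2}}L .$$
Letting $\Lambda\to\infty$ and then $\kappa\to\infty$,
$$\mathbb P(\zeta_1>\tau)\le\mathbb P(\zeta_d\ge\tau e^{-L})+C_0/L .$$
The constant $C_0$ does not depend on $d$. Let $d\to\infty$ along the sequence above, and then $L\to\infty$. This gives $\zeta_1=0$.

By domination in (13), $\zeta_b=0$ for every $b$. Also $\lim1/Z=0$. The subsequence was arbitrary, so $Z_\Lambda\to\infty$.

**Step 3: non-Gaussianity.** Divide (4) by $E_c-1$ and sum over $c\ne1$. The series converges absolutely. By Step 2 and (12),
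$$(E_d-1)\sum_{c\ne1}\Gamma_{cd}=-\mathbb E\big[t_d|\varphi_{11}|^2-t_1|\varphi_{1d}|^2\big]=-(E_d-1)\,\mathbb E|\varphi_{11}\varphi_{1d}|^2 .$$
With Step 1, this proves (5).

The law is invariant under multiplying any row or column by a phase. The four factors in $\Gamma_{cd}$ therefore have zero means and zero pair correlations. So $\Gamma_{cd}$ is a fourth cumulant, and it would vanish for a Gaussian law.

Finally, some $\Gamma_{cd}$ is nonzero, so (4) determines $\lambda$ from the law. By (2) and (13), $1+\eta^1$ is the unique zero in $(1,2)$ of $\sum_a|\varphi_{a1}|^2/(E_a-x)$. The law therefore also determines $m=\lambda/\mathbb E\eta^1$. ∎

## 5. The threshold $1/\pi$: proof of Theorem B(a)

The function $\mu\mapsto\mathbb E\eta_1^1$ is continuous. It is nonincreasing by Lemma 1(1), and it tends to $0$ as $\mu\to+\infty$ by (7). It remains to estimate its limit as $\mu\to-\infty$.

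Let $\mathcal F$ be the Fock space of entire functions with norm
$$\|f\|^2=\frac1{\pi\lambda}\int_{\mathbb C}|f(z)|^2e^{-|z|^2/\lambda}d^2z .$$
Its reproducing kernel is $e^{z\bar w/\lambda}$, so $|f(z)|\le\|f\|e^{|z|^2/2\lambda}$. Let $K$ be the reproducing kernel of the subspace of functions vanishing to order at least $n$ at each $n=2,\dots,\Lambda$.

**Lemma 4.** For $1\le\tau\le2$,
$$\lim_{\mu\to-\infty}\mathbb P(1+\eta^1_1>\tau)=G(\tau):=e^{-(\tau-1)/\lambda}\frac{K(\tau,1)}{K(1,1)} .$$

*Proof.* Take distinct row energies $x$, distinct column energies $s$, and $b_1=1$. The singular value decomposition, two Harish-Chandra–Itzykson–Zuber integrals and Andréief's identity give the standard formula (compare [LSZ])
$$\mathcal Z=\frac{\text{const}}{\Delta(x)\Delta(s)}\det\Big[\int_0^\infty e^{-(x_a+s_b+\mu)y-\lambda y^2/2}dy\Big]_{a,b}.$$
Remove from (6) the factors that do not involve $\xi^1,\dots,\xi^N$, and let $I(x)$ be the integral of what remains. Up to factors independent of $x$,
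$$I(x)\propto\Delta(x)\,e^{-\sum_a(x_a+s_1+\mu)^2/2\lambda}\,\mathcal Z\propto e^{-s_1\sum_ax_a/\lambda}\det[k_\mu(x_a,s_b)],$$
where completing the square gives
$$k_\mu(x,s)=e^{xs/\lambda}\int_{(x+s+\mu)/\sqrt\lambda}^\infty\frac{e^{-t^2/2}}{\sqrt{2\pi}}\,dt .$$
The variable $x_1$ enters the integral $I$ only through the constraint $\xi^1_1\ge x_1$. Hence
$$\mathbb P(\xi^1_1>\tau)=I(\tau,x_2,\dots,x_N)/I(x)\qquad(x_1\le\tau\le x_2).$$

Divide both determinants by the Vandermonde determinants of $(x_a)_{a\ge2}$ and $(s_b)_{b\ge2}$, and let $x,s\to E$. Coinciding rows and columns become derivatives. As $\mu\to-\infty$, $k_\mu\to e^{xs/\lambda}$ with all derivatives. The denominator tends to a nonzero Gram determinant of evaluation and derivative functionals on $\mathcal F$. Taking Schur complements gives the formula. ∎

Consequently
$$\sup_\mu\frac\lambda{m_\Lambda(\mu)}=\int_1^2G(\tau)\,d\tau. \tag{14}$$

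**The case $\lambda\le1/\pi$.** Consider the entire function
$$f(z)=\prod_{n\ge2}(1-z^4/n^4)^n .$$
For $r=|z|$, the function $t\mapsto\log(1+r^4/t^2)$ is convex. The intervals $[n^2-n,n^2+n]$, $n\ge1$, tile $[0,\infty)$ and have midpoints $n^2$. Therefore
$$\sum_{n\ge1}n\log(1+r^4/n^4)\le\frac12\int_0^\infty\log(1+r^4/t^2)\,dt=\frac{\pi r^2}2 .$$
Thus $|f(z)|\le e^{\pi r^2/2}/(1+r^4)$, and $f\in\mathcal F$ whenever $\lambda\le1/\pi$.

It follows that $K(1,1)\ge|f(1)|^2/\|f\|^2>0$ for every $\Lambda$. Since $|K(z,1)|\le e^{|z|^2/2\lambda}K(1,1)^{1/2}$, the entire functions $G$ are locally bounded uniformly in $\Lambda$. As $G(1)=1$, Cauchy's estimate gives $\int_1^2G\ge c$ with $c\in(0,1]$ independent of $\Lambda$. Take $m_*=\lambda/c$, and apply (14) and the intermediate value theorem.

**The case $\lambda>1/\pi$.** For real $x<2$, put $B(x)=e^{-x^2/\lambda}K(x,x)\in(0,1]$. By Lemma 1(2), $G$ is log-concave on $[1,2]$. Hence
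$$\int_1^2G\le1/\gamma,\qquad\gamma:=-G'(1)=-\tfrac12(\log B)'(1).$$
We prove $\gamma\ge c\Lambda$ from three properties of $B$.

*(i) $B$ is log-concave.* The value $B(x_1)$ is the limit of
$$\det[e^{-(x_a-x_b)^2/2\lambda}]_{a,b\ge1}\Big/\det[e^{-(x_a-x_b)^2/2\lambda}]_{a,b\ge2}$$
as $x_a\to E_a$ for $a\ge2$. By the Karlin–McGregor formula, the numerator is a constant times the diagonal of the Dirichlet heat kernel of $\{x_1<\dots<x_N\}$. The Dirichlet heat kernel of a convex domain is jointly log-concave in its two arguments [BL].

*(ii) $B(x_0)\ge1/2$ at $x_0=-\sqrt{2\lambda N}$.* Use the test function
$$f(z)=e^{x_0z/\lambda}\prod_{a\ne1}(1+w_a)e^{-w_a},\qquad w_a=\frac{z-x_0}{x_0-E_a},$$
which has the required zeros. We have $|(1+w)e^{-w}|^2\le e^{|w|^2}$ and $\sum|w_a|^2\le|z-x_0|^2/2\lambda$. So $\|f\|^2\le2e^{x_0^2/\lambda}$, while $f(x_0)=e^{x_0^2/\lambda}$.

*(iii) $B(1)\le e^{-c\Lambda^2}$ for large $\Lambda$.* We use a version of Carleman's formula. Let $f=K(\cdot,1)/K(1,1)^{1/2}$, which has norm 1, and put
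$$u(z)=\log|f(1+z)|-(1+2\operatorname{Re}z)/2\lambda .$$
Then $u$ is subharmonic, $u\le|z|^2/2\lambda$, and $u(0)=\frac12\log B(1)=:-D$. Its Laplacian has mass at least $2\pi j$ at each $j=1,\dots,\Lambda-1$. The sub-mean-value inequality gives
$$\int_0^{2\pi}|u(re^{i\vartheta})|\,d\vartheta\le2\pi(r^2/\lambda+D).$$

Fix a small $\epsilon>0$ and let $\Lambda\ge1/\epsilon$. Choose a smooth $\chi$ with values in $[0,1]$, supported in $[\epsilon\Lambda,\Lambda]$ and equal to 1 on $[2\epsilon\Lambda,\Lambda/2]$, with $r|\chi'|+r^2|\chi''|\le C$. Put $h=\chi(r)r^{-2}\cos2\vartheta$ for $|\vartheta|<\pi/4$, and $h=0$ elsewhere.

The Laplacian of $h$ has line density $2\chi r^{-3}$ on each boundary ray. Its remaining part is $O(r^{-4})$ and is supported in the two transition annuli. The identity $\int h\,\Delta u=\int u\,\Delta h$ therefore gives
$$2\pi\log(1/\epsilon)\le\frac2\lambda\log(1/\epsilon)+C+\frac{CD}{(\epsilon\Lambda)^2},$$
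with $C$ independent of $\epsilon$ and $\Lambda$. Since $\pi>1/\lambda$, a sufficiently small fixed $\epsilon$ yields $D\ge c\Lambda^2$.

Combining (i)–(iii), for large $\Lambda$,
$$2\gamma\ge\frac{\log B(x_0)-\log B(1)}{1-x_0}\ge c\Lambda .$$
By (14), this completes the proof of Theorem B. ∎

## 6. Two dimensions: proof of Theorem A

We return to the notation of Section 1.1. As in [TW], we combine bounds independent of the initial condition with a Doeblin estimate. Here the latter is proved uniformly in the cutoff, using coupling by change of measure as in [ATW].

Let $P_N$ be truncation to indices at most $N$, and put $F_N(\phi)=\phi^3-c_N\phi-\phi c_N$. The finite-dimensional gradient diffusion
$$d\phi^N=-(A\phi^N+gF_N(\phi^N))\,dt+P_N\,dB \tag{15}$$
has invariant measure $\nu_N$. Here $A$ acts entrywise.

Put $z_N=P_Nz$, $Q_N=z_N^2-c_N$ and $W_N=F_N(z_N)$. We use the following results of [SWW], for small $\varepsilon>0$ and all $p,T<\infty$.

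- Appendix E: $z_N$ and $W_N$ converge in $L^p(\Omega;C_TH^{-1/2-\varepsilon})$. Also $Q_N$ converges in $L^p(\Omega;C_TM^{1/2-\varepsilon})$, where $\|Q\|_{M^s}=\sup A_{mn}^s|Q_{mn}|$. Call the limits $z,W_\infty,Q_\infty$.
- Theorems 1.1 and 1.3: $v$ is a global mild solution of $\dot v=-Av-g(W_\infty+\mathcal N_\infty(v))$. It is continuous in $H^0$, and $t^{1/2-\varepsilon}\|v(t)\|_{1/2-\varepsilon}$ is locally bounded.

Here, for $N\le\infty$,
$$\mathcal N_N(v)=v^3+zv^2+vzv+v^2z+zvz+Q_Nv+vQ_N .$$
If $v=P_Nv$, then $F_N(z_N+v)=W_N+P_N\mathcal N_N(v)$.

**Step 1: multilinear bounds.** Let $\delta=1/12$ and $D=\operatorname{diag}(m+1)$. Write $z=\ell+\ell^*$ with $\ell$ lower triangular.

The rows of $\ell$ with $2^i\le m+1<2^{i+1}$ form a matrix of size at most $2^{i+1}$. Its entries are independent centered Gaussians of variance at most $2^{-i}$. By the standard Gaussian matrix bound, its operator norm has moments bounded uniformly in $i$. Summing over $i$ shows that $\|D^{-\delta}\ell\|_{op}$ has all moments.

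Also $\|D^{-1/3}Q_ND^{-1/3}\|_0\le C\|Q_N\|_{M^{1/2-\varepsilon}}$, because $A_{mn}^2\ge(m+1)(n+1)$. Put
$$X=C\big(1+\|D^{-\delta}\ell\|_{op}^2+\|Q_N\|_{M^{1/2-\varepsilon}}\big).$$
Then $\sup_N\mathbb E\int_0^TX^p\,dt<\infty$ for every $p$. Inserting powers of $D$ and applying Cauchy–Schwarz gives
$$|\operatorname{Tr}(Q_Nhk)|+|\operatorname{Tr}(zhzk)|\le X\|h\|_{1/3}\|k\|_{1/3},$$
$$|\operatorname{Tr}(zhkl)|\le X\big(\|hk\|_0\|l\|_\delta+\|h\|_\delta\|kl\|_0\big).$$
By duality,
$$\|\mathcal N_N(v)-\mathcal N_N(v')\|_{-1/3}\le CX\big(\|v-v'\|_{1/3}+(1+\|v\|_\delta+\|v'\|_\delta)^2\|v-v'\|_\delta\big). \tag{16}$$

For Hermitian $\rho$, the pairing $\langle\mathcal N_N(v+\rho)-\mathcal N_N(v),\rho\rangle$ equals $\operatorname{Tr}\rho^4+3\operatorname{Tr}((z+v)\rho^3)$ plus terms quadratic in $\rho$. By the bounds above and $\|\rho^2\|_0^2=\operatorname{Tr}\rho^4$, it is at least
$$\tfrac12\operatorname{Tr}\rho^4-C(X+\|v\|_\delta)^2\|\rho\|_{1/3}^2 .$$
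Put $\kappa(v)=C(X+\|v\|_\delta)^6$. Interpolation and Young's inequality give
$$\big\langle A\rho+g(\mathcal N_N(v+\rho)-\mathcal N_N(v)),\rho\big\rangle\ge\tfrac12\|\rho\|_{1/2}^2+\tfrac g2\operatorname{Tr}\rho^4-\kappa(v)\|\rho\|_0^2. \tag{17}$$

Splitting $\sum_m(\rho^2)_{mm}$ at $m+1=L$ gives $\|\rho\|_0^2\le(L\operatorname{Tr}\rho^4)^{1/2}+L^{-1}\|\rho\|_{1/2}^2$ for every $L>0$. Hence
$$\|\rho\|_0^3\le C\big(\|\rho\|_{1/2}^2+\operatorname{Tr}\rho^4\big). \tag{18}$$

**Step 2: bounds independent of the initial condition.** Put $y(t)=-g\int_0^te^{-(t-s)A}W_N\,ds$. Its norm in $C_TH^{1/3}$ has moments bounded uniformly in $N$. For any solution of (15), $w=\phi^N-z_N-y$ satisfies
$$\dot w=-Aw-gP_N\mathcal N_N(y+w).$$
Apply (17) with $v=y$ and $\rho=w$, bound $\mathcal N_N(y)$ by (16), and use (18). This gives
$$\frac d{dt}\|w\|_0^2+c\|w\|_{1/2}^2+c\|w\|_0^3\le J,$$
where $J$ is a fixed polynomial in $X$ and $\|y\|_{1/3}$ with positive coefficients. Comparison with $\dot a=-ca^{3/2}$ yields
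$$\|w(t)\|_0^2\le Ct^{-2}+\int_0^tJ .$$
Integrating the differential inequality also bounds $\int_1^2\|w\|_{1/2}^2$. Moreover $\|w\|_\delta^6\le\|w\|_{1/2}\|w\|_0^5$.

So there are a constant $R$ independent of $N$ and an event $\Omega_N$ of probability at least $1/2$ on which, for every initial condition,
$$\|w(1)\|_0\le R,\qquad\int_1^2\kappa(y+w)\,dt\le R. \tag{19}$$

**Step 3: a uniform Doeblin bound.** Let $\psi,\psi'$ solve (15) from arbitrary deterministic initial conditions, with the same noise. Let $\tilde\psi=\psi'$ on $[0,1]$. On $[1,2)$, add to the equation for $\tilde\psi$ the drift
$$h=-\frac\rho{2-t},\qquad\rho=\tilde\psi-\psi .$$
Switch this drift off at the first time that $\|h\|_0\ge R':=2Re^R+1$.

Until that time, (17) and (19) give, on $\Omega_N$,
$$\|\rho(t)\|_0\le(2-t)\,2Re^R .$$
So on $\Omega_N$ the drift is never switched off, and $\tilde\psi(2)=\psi(2)$.

The drift is adapted and bounded by $R'$. By Girsanov's theorem there is a density $\mathcal E$ such that $\tilde\psi$ has, under $\mathcal E\,d\mathbb P$, the law of $\psi'$. It satisfies $\mathbb E\mathcal E^{-1}\le e^{R'^2}$.

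With $\beta=e^{-R'^2}/4$, Markov's inequality gives $\mathbb P(\mathcal E<\beta)\le1/4$. The laws of $\psi(2)$ and $\psi'(2)$ therefore both dominate the measure
$$\beta\,\mathbb P\big(\psi(2)\in\cdot\,,\ \Omega_N,\ \mathcal E\ge\beta\big),$$
whose mass is at least $\beta/4$. Iterating with the Markov property gives
$$\|\operatorname{Law}\phi^N(t)-\nu_N\|_{TV}\le(1-\beta/4)^{\lfloor t/2\rfloor} \tag{20}$$
for every $N$ and every initial law.

**Step 4: removing the cutoff.** Take $\phi^N(0)=P_N\phi(0)$. Then $\phi^N-z_N$ is a fixed point of
$$\Psi_N(u)(t)=P_N\Big(e^{-tA}v(0)-g\int_0^te^{-(t-s)A}\big(W_N+\mathcal N_N(u)\big)ds\Big),$$
and $v$ is a fixed point of $\Psi_\infty$.

Pass to any subsequence along which $z_N,Q_N,W_N$ converge almost surely. For $\tau\le1$, use the norm $\sup_{t\le\tau}(\|u\|_0+t^{1/3}\|u\|_{1/3})$. On a ball for this norm, the right side of (16) is at most $CXt^{-1/3}$ times the norm of the difference.

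Now use $\|e^{-tA}f\|_{s+r}\le Ct^{-r}\|f\|_s$ and Hölder's inequality with $p$ large. The Lipschitz constant of $\Psi_N$ on the ball is at most $C\tau^{1/3-1/p}\|X\|_{L^p(0,1)}$. So for small $\tau$ the maps $\Psi_N$ are contractions of a common ball, uniformly in $N$.

For fixed $u$, we have $\Psi_N(u)\to\Psi_\infty(u)$. For the first term this follows from $P_Nv(0)\to v(0)$ in $H^0$. For the integral, use the convergence of $Q_N,W_N$ and the bound $\|(1-P_N)f\|_s\le N^{-\varepsilon}\|f\|_{s+\varepsilon}$; the time singularities remain integrable for small $\varepsilon$.

Hence the fixed points converge. Since $\|v\|_0$ is locally bounded, finitely many restarts cover any bounded time interval. Thus $\phi^N(t)\to\phi(t)$ in probability in $H^{-1/2-\varepsilon}$, for every $t$.

In the bounded-Lipschitz metric $d$, (20) now gives
$$\limsup_{N,N'\to\infty}d(\nu_N,\nu_{N'})\le Ce^{-ct}\quad\text{for every }t.$$
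So $\nu_N$ converges weakly to a probability measure $\nu$. Total variation distance is lower semicontinuous under weak convergence, so (20) passes to the limit. This proves Theorem A. ∎
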